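\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\id}{\operatorname{id}}

\numberwithin{equation}{section}
\newtheorem{mainTheorem}{Theorem}
\renewcommand{\themainTheorem}{\Alph{mainTheorem}}
\newtheorem{mainCorollary}[mainTheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Cohomology free skew products]{The Herman--Katok conjecture for compact group cocycles and Hamiltonian skew products}
\author{Claude}
\date{Autonomous unpublished manuscript}

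\begin{document}

\begin{abstract}
Herman and Katok conjectured that a diffeomorphism over which every smooth function is smoothly cohomologous to a constant is conjugate to a Diophantine translation of a torus. We prove the conjecture for all quasi-periodic cocycles on $\T^d\times G$, where $G$ is a compact connected Lie group. The number of frequencies is arbitrary, and there is no smallness or arithmetic assumption. We also prove it for all Hamiltonian skew products over translations, for symplectomorphisms of tori in every dimension and homotopy class, and for symplectomorphisms of closed $4$-manifolds. As a consequence, no quasi-periodically forced Hamiltonian vector field on a closed symplectic manifold is globally hypoelliptic.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a smooth diffeomorphism of a closed connected manifold $M$. We call $f$ \emph{cohomology free} if, for every $\varphi\in C^\infty(M)$, the equation
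\begin{equation}\label{eq:coh}
u\circ f-u=\varphi-c
\end{equation}
is solved by some $u\in C^\infty(M)$ and some constant $c$. The translation of $\T^d$ by $\alpha$ has this property exactly when $\alpha$ is \emph{Diophantine}, that is, when $\operatorname{dist}(k\cdot\alpha,\Z)\geq C|k|^{-\tau}$ for some $C,\tau>0$ and all $k\in\Z^d\setminus\{0\}$. The \emph{Herman--Katok conjecture} \cite{Herman,Hurder,Katok} asserts that, up to smooth conjugacy, there are no other examples. Its version for flows, where \eqref{eq:coh} is replaced by $Xu=\varphi-c$, is equivalent to the conjecture of Greenfield and Wallach on globally hypoelliptic vector fields \cite{GW,ChenChi,Forni}.

For flows the conjecture is known in dimension three \cite{Forni,Kocsard}, for homogeneous flows \cite{FFRH}, and on nilmanifolds \cite{Sandfeldt}. F.~and J.~Rodriguez Hertz \cite{RR} showed that a cohomology free system fibers over a Diophantine one, on a torus determined by the first cohomology. This directs attention to skew products over translations. The basic examples are the \emph{quasi-periodic cocycles}
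\begin{equation}\label{eq:cocycle}
f(x,g)=(x+\alpha,A(x)g),\qquad (x,g)\in\T^d\times G,
\end{equation}
where $G$ is a compact Lie group and $A:\T^d\to G$ is smooth.

These maps can come very close to being cohomology free. Avila, Fayad and Kocsard \cite{AFK} constructed cocycles for which \eqref{eq:coh} is solvable for a dense set of functions $\varphi$. Karaliolios \cite{Karaliolios} then studied whether the class contains an actual counterexample to the conjecture. Using KAM theory and renormalization, he excluded this in the almost reducible regime, which contains the cocycles close to constants, and for $d=1$ when $\alpha$ is recurrent Diophantine. The problem remained open for general cocycles, in particular for cocycles with several frequencies that are far from constants. Our first theorem solves it, also on non-trivial bundles.

\begin{mainTheorem}\label{thm:A}
Let $G$ be a compact connected Lie group, $\pi:M\to\T^d$ a smooth principal $G$-bundle, and $f$ a bundle automorphism covering a translation. If $f$ is cohomology free, then $G$ is a torus and $f$ is smoothly conjugate to a Diophantine translation. In particular, if $G$ is not abelian, then no cocycle \eqref{eq:cocycle} is cohomology free.
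\end{mainTheorem}

The compact group can be replaced by the group $\Ham(F)$ of Hamiltonian diffeomorphisms of a closed symplectic manifold. The fiber maps are then no longer isometries, and the skew product may well be minimal and uniquely ergodic, as shown by Polterovich \cite{Polterovich}.

\begin{mainTheorem}\label{thm:B}
Let $(F,\omega)$ be a closed connected symplectic manifold of positive dimension. Let $h$ be a symplectomorphism of $F$, let $(k_x)_{x\in\T^d}$ be a smooth family in $\Ham(F)$, and put
\begin{equation}\label{eq:skew}
f(x,y)=\bigl(x+\alpha,\,h(k_x(y))\bigr),\qquad (x,y)\in\T^d\times F.
\end{equation}
If $h$ is Hamiltonian, or if the Euler characteristic $\chi(F)$ is non-zero, then $f$ is not cohomology free.
\end{mainTheorem}

The third theorem concerns maps that are not given as skew products. For diffeomorphisms of tori the difficulty is to determine the homotopy class. Luz and dos Santos \cite{LS} did this in low dimensions. A solution in all dimensions was announced in the preprint \cite{dosSantos}, but the question is recorded as open in \cite{Sandfeldt}. We settle it for symplectomorphisms, without using \cite{dosSantos}.

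\begin{mainTheorem}\label{thm:C}
Let $f$ be a cohomology free symplectomorphism of a closed connected symplectic manifold $(M,\omega)$. Assume that one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $M$ is homotopy equivalent to a torus,
\item $\dim M\leq4$.
\end{enumerate}
Then $f$ is smoothly conjugate to a Diophantine translation.
\end{mainTheorem}

There are two consequences, one for homogeneous fibers and one for the Greenfield--Wallach conjecture.

\begin{mainCorollary}\label{cor:D}
Let $G$ be a compact connected Lie group with Lie algebra $\g$. Let $H\leq G$ be a closed subgroup whose adjoint action fixes a non-zero vector of $[\g,\g]$. Then no smooth map $(x,gH)\mapsto(x+\alpha,A(x)gH)$ of $\T^d\times G/H$ is cohomology free.
\end{mainCorollary}

\begin{mainCorollary}\label{cor:E}
Let $d\geq1$ and $\nu\in\R^d$.
\begin{enumerate}[label=(\roman*)]
\item Let $G$ be a compact connected Lie group. Let $X$ be a $G$-invariant vector field on a principal $G$-bundle over $\T^d$ that projects to the constant field $\nu$. If $X$ is globally hypoelliptic, then it is smoothly conjugate to a Diophantine constant field on a torus.
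\item Let $F$ be as in Theorem~\ref{thm:B} and $\psi\in C^\infty(\T^d\times F)$. Let $V_\psi$ be the vertical vector field that is Hamiltonian on each fiber $\{x\}\times F$, with Hamiltonian $\psi(x,\cdot)$. Then $\nu\cdot\partial_x+V_\psi$ is not globally hypoelliptic.
\end{enumerate}
\end{mainCorollary}

\begin{remark}
Theorems~\ref{thm:A} and~\ref{thm:B} come from one observation. The derivative of the cocycle along the base is an infinitesimal symmetry of the fiber. In both settings such symmetries are described by \emph{functions} on the total space, on which $f$ acts by composition. The scalar equation \eqref{eq:coh} therefore produces an invariant connection, and no reducibility theory is needed. For circle fibers, the device of correcting lifts of the coordinate fields by solutions of a cohomological equation appears in \cite[Section~5.1]{Forni} and \cite[Section~4.2]{Sandfeldt}.
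\end{remark}

\begin{remark}
We do not decide the conjecture for general diffeomorphisms or for general symplectomorphisms. Corollary~\ref{cor:D} covers complex flag manifolds and the spheres $U(n)/U(n-1)$ with $n\geq2$. It does not cover $SO(n+1)/SO(n)$ with $n\geq3$, to which the local results of \cite{Karaliolios} do apply. For these fibers the adjoint representation does not occur in $C^\infty(G/H)$, and our argument gives no information.
\end{remark}

\section{Background and definitions}

Manifolds are closed and connected, and all maps are smooth. We allow $d=0$, in which case $\T^d$ is a point. Cohomology has real coefficients unless stated otherwise. Equation \eqref{eq:coh} is applied to vector-valued functions one component at a time.

\subsection{The cohomological equation}

The next two lemmas are standard; compare \cite{Katok,Kocsard}.

\begin{lemma}\label{lem:basic}
Let $f:M\to M$ be cohomology free.
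\begin{enumerate}[label=(\roman*)]
\item There is a unique $f$-invariant probability measure $\mu$. It is given by a smooth positive density, and $f$ is minimal. In \eqref{eq:coh} we have $c=\int\varphi\,d\mu$, and $u$ is unique up to an additive constant.
\item If $p:M\to B$ is a submersion and $g$ is a diffeomorphism of $B$ with $p\circ f=g\circ p$, then $g$ is cohomology free.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a smooth positive density $m$, write $f^*m=e^{\varphi}m$, and solve \eqref{eq:coh} for this $\varphi$. The density $\mu=e^{-u}m$ satisfies $f^*\mu=e^c\mu$, and comparing total masses gives $c=0$. We normalize $\mu$ to have mass one.

For an arbitrary $\varphi$, integrating \eqref{eq:coh} shows that every invariant probability measure gives $\varphi$ the integral $c$. Thus $\mu$ is the only such measure. A non-empty closed invariant set carries an invariant measure and so contains $\operatorname{supp}\mu=M$. Hence $f$ is minimal, and continuous invariant functions are constant. This proves (i).

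For (ii), let $\mu_b$ be the conditional measure of $\mu$ on $p^{-1}(b)$. These measures depend smoothly on $b$, and $f_*\mu_b=\mu_{g(b)}$. If $u\circ f-u=\varphi\circ p-c$, then $v(b)=\int u\,d\mu_b$ solves $v\circ g-v=\varphi-c$.
\end{proof}

\begin{lemma}\label{lem:return}
Let $X$ be a cohomology free vector field, and let $N$ be a global cross section with constant return time $T$. Then the return map $f:N\to N$ is cohomology free.
\end{lemma}

\begin{proof}
Let $\phi_t$ be the flow of $X$, and let $\rho$ be a smooth function with compact support in $(0,T)$ and integral one. Given $\varphi\in C^\infty(N)$, put $\tilde\varphi(\phi_t(y))=\rho(t)\varphi(y)$ for $y\in N$ and $0\leq t\leq T$. Solve $X\tilde u=\tilde\varphi-c$. Integrating along orbits, we see that $u=\tilde u|_N$ satisfies $u\circ f-u=\varphi-cT$.
\end{proof}

\subsection{Fixed points and Hamiltonian diffeomorphisms}

We use the following known results.

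\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If a diffeomorphism of $N$ has no periodic point, then every complex number has the same algebraic multiplicity as an eigenvalue on $H^{\rm even}(N)$ and on $H^{\rm odd}(N)$. In particular $\chi(N)=0$. This follows from the vanishing of the Lefschetz numbers of all iterates \cite{Fuller}.
\item\label{F2} The time-dependent vector field generating a smooth path in $\Ham(F)$ is Hamiltonian at every time \cite{Banyaga}.
\item\label{F3} Every Hamiltonian diffeomorphism of a closed symplectic manifold $F$ has a fixed point. Indeed, if all fixed points are non-degenerate, then their number is at least the sum of the rational Betti numbers of $F$ \cite{FukayaOno,LiuTian}.
\end{enumerate}
Only the case $\chi(F)=0$ of Theorem~\ref{thm:B} and of Corollary~\ref{cor:E}(ii) depends on \ref{F3}.

\subsection{Maps commuting with a minimal diffeomorphism}

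\begin{lemma}\label{lem:central}
Let $f:M\to M$ be a minimal diffeomorphism.
\begin{enumerate}[label=(\roman*)]
\item A diffeomorphism that commutes with $f$ and has a fixed point is the identity.
\item If $f$ preserves a smooth Riemannian metric, then $f$ is smoothly conjugate to a translation of a torus.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the fixed point set is closed, non-empty and $f$-invariant. In (ii) the closure $\mathcal K$ of $\{f^n\}$ in the isometry group is a compact abelian Lie group acting smoothly on $M$. It acts transitively by minimality, and freely by (i). An orbit map $\mathcal K\to M$ is therefore a diffeomorphism. So $\mathcal K$ is connected, hence a torus, and the orbit map conjugates $f$ to a translation.
\end{proof}

\begin{definition}\label{def:horizontal}
Let $\pi:M\to\T^d$ be a fibration with connected fibers, and suppose that $\pi\circ f=\pi+\alpha$ with $\alpha\in\R^d$. A \emph{horizontal action} is an $\R^d$-action $\Phi$ on $M$ that commutes with $f$ and satisfies $\pi\circ\Phi_t=\pi+t$. Its \emph{holonomy maps} are
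\[
\gamma_0=\Phi_{-\alpha}\circ f,\qquad \gamma_j=\Phi_{e_j}\quad(1\leq j\leq d),
\]
where $e_1,\dots,e_d$ is the standard basis of $\Z^d$.
\end{definition}

The holonomy maps preserve every fiber of $\pi$. They commute with each other, with $\Phi$ and with $f$.

\begin{lemma}\label{lem:holonomy}
Suppose that $f$ is minimal and has a horizontal action. If each of $\gamma_0,\dots,\gamma_d$ has a periodic point, then the fibers of $\pi$ are points.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:central}(i) each $\gamma_j$ has finite order, so these maps generate a finite group $\Gamma$. Fix $m\in M$ and consider the compact set
\[
Y=\{\Phi_t(\gamma(m)) : t\in[0,1]^d,\ \gamma\in\Gamma\}.
\]
It is invariant under $\Gamma$. It is invariant under $\Phi$, because $\Phi_n\in\Gamma$ for $n\in\Z^d$. Hence it is invariant under $f=\Phi_\alpha\circ\gamma_0$, and $Y=M$. But $Y$ meets the fiber through $m$ in the finite set $\Gamma m$, and that fiber is connected.
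\end{proof}

\section{Invariant connections}

In this section we construct the invariant geometric structures on which the three theorems rest.

\subsection{Principal bundles}

We need an elementary fact from spectral theory.

\begin{lemma}\label{lem:spectral}
Let $U$ be a unitary operator on a Hilbert space and let $\varphi\neq0$ be a vector. There is $z\in\C$ with $|z|=1$ such that $\varphi$ is not in the range of $U-z$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the spectral measure of $\varphi$. Repeated bisection of the unit circle gives nested closed arcs $I_k$ of length $2\pi2^{-k}$ with $\sigma(I_k)\geq2^{-k}\|\varphi\|^2$. Let $z$ be their common point. If $\varphi=(U-z)u$, then the spectral theorem gives $\sigma(I_k)\leq(2\pi2^{-k})^2\|u\|^2$. For large $k$ the two bounds are incompatible.
\end{proof}

\begin{proposition}\label{prop:principal}
Let $\pi:M\to\T^d$ and $f$ be as in Theorem~\ref{thm:A}, with $f$ cohomology free. Then $f$ preserves a smooth principal connection.
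\end{proposition}

\begin{proof}
We write the action of $G$ on the right, and we write $dx_j$ also for its pull-back to $M$. These forms are $f$-invariant. Since $G$ commutes with $f$, it preserves the unique invariant measure $\mu$.

\emph{Step 1: a connection that is invariant up to central terms.}
Let $\theta_0\in\Omega^1(M;\g)$ be any connection form. Then $f^*\theta_0$ is also a connection form, so
\[
f^*\theta_0-\theta_0=\sum_{j=1}^d\varphi_j\,dx_j,
\]
where the functions $\varphi_j:M\to\g$ satisfy $\varphi_j(mg)=\Ad(g^{-1})\varphi_j(m)$. Solve
\[
u_j\circ f-u_j=\varphi_j-c_j,\qquad \int u_j\,d\mu=0,
\]
with $u_j\in C^\infty(M;\g)$ and $c_j\in\g$. For $g\in G$, the function $m\mapsto\Ad(g)u_j(mg)$ has mean zero and solves the same equation with $\Ad(g)c_j$ in place of $c_j$. The uniqueness in Lemma~\ref{lem:basic}(i) gives
\[
\Ad(g)c_j=c_j,\qquad u_j(mg)=\Ad(g^{-1})u_j(m).
\]
Thus each $c_j$ is central, and $\theta=\theta_0-\sum_ju_j\,dx_j$ is a connection form with
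\begin{equation}\label{eq:shear}
f^*\theta-\theta=\sum_{j=1}^dc_j\,dx_j.
\end{equation}

\emph{Step 2: the central terms vanish.}
Suppose that $c_j\neq0$ for some $j$. The center of $\g$ injects into the Lie algebra of the torus $G/[G,G]$. So there is a unitary character $\xi$ of $G$ with $\xi(\exp tc_j)=e^{i\kappa t}$ and $\kappa\neq0$. Put
\[
\mathcal E=\{u\in C^\infty(M;\C): u(mg)=\xi(g)u(m)\text{ for all }m,g\}.
\]
A local trivialization shows that $\mathcal E\neq0$. The operator $Uu=u\circ f$ is unitary on $L^2(\mu)$ and preserves $\mathcal E$. Every $\varphi\in\mathcal E$ has mean zero, so $\varphi=(U-1)u$ for a smooth $u$. Replacing $u(m)$ by $\int_G\overline{\xi(g)}\,u(mg)\,dg$, we may take $u\in\mathcal E$. Therefore $U-1$ maps $\mathcal E$ onto $\mathcal E$.

Let $W$ be the $\theta$-horizontal lift of $\partial/\partial x_j$, and let $w_t$ be its flow. This flow commutes with $G$, so $S_tu=u\circ w_t$ defines a bijection of $\mathcal E$. By \eqref{eq:shear} we have $f_*W=W+Z$, where $Z$ is the fundamental vector field of $c_j$. The fields $W$ and $Z$ commute, whence
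\[
f(w_t(m))=w_t(f(m))\cdot\exp(tc_j).
\]
On $\mathcal E$ this reads $S_tU=e^{i\kappa t}US_t$, and so
\[
S_t(U-1)S_t^{-1}=e^{i\kappa t}U-1.
\]
It follows that $U-z$ maps $\mathcal E$ onto $\mathcal E$ for every $z$ of modulus one. This contradicts Lemma~\ref{lem:spectral}. Hence all $c_j$ vanish, and $f^*\theta=\theta$.
\end{proof}

\subsection{Hamiltonian skew products}

For a real function $\varphi\in C^\infty(\T^d\times F)$, let $V_\varphi$ be the vertical vector field defined on each fiber by $\iota_{V_\varphi}\omega=d_y\varphi$. It vanishes identically exactly when $\varphi$ depends only on $x$. With $\partial_j=\partial/\partial x_j$, and with the appropriate sign convention for the fiberwise Poisson bracket,
\begin{equation}\label{eq:brackets}
[\partial_j,V_\varphi]=V_{\partial_j\varphi},\qquad [V_\varphi,V_\psi]=V_{\{\varphi,\psi\}}.
\end{equation}
A map $f$ of the form \eqref{eq:skew} is symplectic on the fibers, so it acts on these fields by
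\begin{equation}\label{eq:pull}
f^*V_\varphi=V_{\varphi\circ f}.
\end{equation}

\begin{proposition}\label{prop:ham}
If the map $f$ in \eqref{eq:skew} is cohomology free, then it has a horizontal action $\Phi$. Moreover, $\Phi_t(x,y)=(x+t,\ell_{t,x}(y))$ with $\ell_{t,x}\in\Ham(F)$.
\end{proposition}

\begin{proof}
Differentiating \eqref{eq:skew} gives
\[
f^*\partial_j=\partial_j-(Dk_x)^{-1}\partial_jk_x.
\]
By \ref{F2} the field $(\partial_jk_x)\circ k_x^{-1}$ is Hamiltonian for each $x$, and so is its pull-back $(Dk_x)^{-1}\partial_jk_x$. Normalized to vanish at a base point of $F$, the Hamiltonians depend smoothly on $x$. Thus $f^*\partial_j=\partial_j+V_{\varphi_j}$ with $\varphi_j\in C^\infty(\T^d\times F)$.

Solve $u_j\circ f-u_j=\varphi_j-c_j$ and put $W_j=\partial_j-V_{u_j}$. Constants generate the zero field, so \eqref{eq:pull} gives
\[
f^*W_j=\partial_j+V_{\varphi_j}-V_{u_j\circ f}=\partial_j-V_{u_j}=W_j.
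\]

We claim that the fields $W_j$ commute. By \eqref{eq:brackets} we have $[W_i,W_j]=V_K$ for a smooth function $K$. We may choose $K$ to have mean zero on every fiber, with respect to the symplectic volume. The bracket is $f$-invariant, so $K\circ f-K$ depends only on $x$. This difference also has mean zero on every fiber, so it vanishes. By minimality $K$ is constant, and $[W_i,W_j]=0$.

The fields $W_1,\dots,W_d$ therefore generate a horizontal action $\Phi$. The map $\ell_{t,x}$ is the time-one map of the time-dependent Hamiltonian $-\sum_jt_ju_j(x+st,\cdot)$, $s\in[0,1]$.
\end{proof}

\subsection{Invariant $1$-forms of a symplectomorphism}

Let $E\subset H^1(M)$ be the \emph{generalized} eigenspace of $f^*$ for the eigenvalue $1$. It is a rational subspace. Put $b=\dim E$ and $E_\Z=E\cap H^1(M;\Z)$. The following lemma combines the fibration theorem of \cite{RR} with the classical obstruction for skew shifts \cite{Katok}.

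\begin{lemma}\label{lem:fibration}
If $f$ is cohomology free, then $f^*$ is the identity on $E$. There is a fibration $\pi:M\to\T^b$ with connected fibers such that $\pi^*H^1(\T^b)=E$ and $\pi\circ f=\pi+\alpha$, with $\alpha$ Diophantine.
\end{lemma}

\begin{proof}
Represent an invariant integral class by a map $s:M\to\T$. The map $s\circ f-s$ is null-homotopic, so it lifts to a real function. By \eqref{eq:coh} we can change $s$ within its homotopy class so that $s\circ f=s+a$ with $a$ constant. If the class is non-zero, then $a$ is irrational. Otherwise a non-zero multiple of $s$ would be invariant, hence constant.

Suppose that $f^*\neq\id$ on $E$. Since $f^*-\id$ is nilpotent on $E_\Z$, there are integral classes $c\neq0$ and $c'$ with $f^*c=c$ and $f^*c'=c'+c$. As above, we can represent them by maps $s,s'$ with
\[
s\circ f=s+a,\qquad s'\circ f=s'+s+a'.
\]
For $\varphi=e^{2\pi is'}$, the function $\varphi\circ f^n$ is a constant multiple of $e^{2\pi ins}\varphi$. As $a$ is irrational, $\int e^{2\pi ins}\,d\mu=0$ for $n\neq0$. So the functions $\varphi\circ f^n$ are orthonormal in $L^2(\mu)$. They all have the same mean, which is zero by Bessel's inequality. Equation \eqref{eq:coh} then makes the sums $\sum_{n<N}\varphi\circ f^n$ bounded, whereas their $L^2$ norm is $\sqrt N$. This contradiction shows that $f^*=\id$ on $E$.

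Choose a basis $c_1,\dots,c_b$ of $E_\Z$, and representatives $s_j$ with $s_j\circ f=s_j+\alpha_j$. Put $\pi=(s_1,\dots,s_b)$. A non-trivial real linear combination of the forms $ds_j$ is invariant and not exact. By minimality it has no zeros. Thus $\pi$ is a submersion, and hence a fibration. The group $E_\Z$ is a direct summand of $H^1(M;\Z)$, so $\pi$ is surjective on fundamental groups and its fibers are connected. Finally, $\alpha$ is Diophantine by Lemma~\ref{lem:basic}(ii).
\end{proof}

Assume now that $f$ also preserves a symplectic form $\omega$, and let $\dim M=2n$. For $c\in E$ let $\theta_c$ be the linear combination of the forms $ds_j$ that represents $c$. Define the vector field $Y_c$ by $\iota_{Y_c}\omega=\theta_c$. It is $f$-invariant, and it has no zeros if $c\neq0$. The function
\[
\sigma(c,c')=\omega(Y_c,Y_{c'})=\theta_c(Y_{c'})
\]
is $f$-invariant, hence constant. So $\sigma$ is a skew-symmetric form on $E$. It satisfies the pointwise identity
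\begin{equation}\label{eq:sigma}
n\,\theta_c\wedge\theta_{c'}\wedge\omega^{n-1}=\sigma(c,c')\,\omega^n.
\end{equation}

\begin{proposition}\label{prop:action}
The fields $Y_c$ generate a locally free symplectic action $\Psi$ of the vector group $E$, which commutes with $f$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item if $\sigma$ is non-degenerate, then the fibers of $\pi$ are symplectic submanifolds, and a linear reparametrization of $\Psi$ is a horizontal action;
\item if $\dim\ker\sigma=2n-b$, then $\pi$ is a principal torus bundle and $f$ is an automorphism of it.
\end{enumerate}
In all cases $\dim\ker\sigma\leq2n-b$.
\end{proposition}

\begin{proof}
The forms $\theta_c$ are closed, so the fields $Y_c$ preserve $\omega$. They commute because
\[
\iota_{[Y_c,Y_{c'}]}\omega=\mathcal L_{Y_c}\theta_{c'}=d\bigl(\theta_{c'}(Y_c)\bigr)=0.
\]
The resulting action satisfies $\pi\circ\Psi_c=\pi+L(c)$, where $L(c)=(\sigma(c_j,c))_{j=1}^b$. The tangent space to a fiber is the $\omega$-orthogonal complement of the span of the fields $Y_c$.

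If $\sigma$ is non-degenerate, then this span is symplectic and $L$ is invertible. This gives (i), with $\Phi_t=\Psi_{L^{-1}t}$.

In general, $\ker\sigma=\ker L$ acts locally freely and preserves each fiber, so its dimension is at most $2n-b$. If equality holds, it acts transitively on each fiber, because the fibers are connected. By Lemma~\ref{lem:central}(i) all points have the same stabilizer $\Lambda\leq\ker\sigma$, and $\Lambda$ is a lattice since the fibers are compact. The torus $\ker\sigma/\Lambda$ acts freely, commutes with $f$, and has the fibers as its orbits. This proves (ii).
\end{proof}

\section{Rigidity of cohomology free diffeomorphisms}

\subsection{Proof of Theorem \ref{thm:A}: compact group cocycles}

Let $\theta$ be the invariant connection form given by Proposition~\ref{prop:principal}. Choose an inner product on $\g$. Then
\[
\sum_{j=1}^d dx_j^2+\langle\theta,\theta\rangle
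\]
is a smooth $f$-invariant Riemannian metric on $M$. By Lemmas~\ref{lem:basic}(i) and~\ref{lem:central}(ii), $f$ is smoothly conjugate to a minimal translation of a torus. This translation is cohomology free, so it is Diophantine.

If a diffeomorphism $\gamma$ of a torus commutes with a minimal translation, then $\gamma(z)-z$ is invariant, hence constant. The group $G$ acts freely and commutes with $f$, so it embeds in the group of translations. Therefore $G$ is abelian, and being compact and connected it is a torus.

The cocycle \eqref{eq:cocycle} is an automorphism of the trivial bundle $\T^d\times G$, so the last assertion follows. \qed

\subsection{Proof of Theorem \ref{thm:B}: Hamiltonian skew products}

Suppose that $f$ is cohomology free, and let $\Phi$ be the horizontal action from Proposition~\ref{prop:ham}. On the fiber $\{0\}\times F$, the holonomy maps are
\[
\gamma_0=\ell_{-\alpha,\alpha}\circ h\circ k_0,\qquad \gamma_j=\ell_{e_j,0}\quad(1\leq j\leq d).
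\]
If $\chi(F)\neq0$, each of them has a periodic point by \ref{F1}. If $h$ is Hamiltonian, then all of them are Hamiltonian, and each has a fixed point by \ref{F3}. In both cases Lemma~\ref{lem:holonomy} shows that $F$ is a point. This contradicts $\dim F>0$. \qed

\subsection{Proof of Theorem \ref{thm:C} (i): symplectic tori}

We first show that $\sigma$ is non-degenerate. We may assume $b>0$. Write $H^1(M)=E\oplus E'$, where $E'$ is $f^*$-invariant and $1$ is not an eigenvalue of $f^*$ on $E'$. The cohomology ring of $M$ is the exterior algebra on $H^1(M)$, so
\[
H^2(M)=\Lambda^2E\oplus(E\otimes E')\oplus\Lambda^2E'.
\]
Since $f^*=\id$ on $E$, the middle summand contains no non-zero invariant class. Hence $[\omega]=\eta+\eta'$ with $\eta\in\Lambda^2E$ and $\eta'\in\Lambda^2E'$. As $[\omega]^n\neq0$, the number $b=2r$ is even, and both $\eta^r$ and $(\eta')^{n-r}$ are non-zero. For $c,c'\in E$ we obtain
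\[
c\wedge c'\wedge[\omega]^{n-1}=\binom{n-1}{r-1}\,c\wedge c'\wedge\eta^{r-1}\wedge(\eta')^{n-r}.
\]
The right-hand side is a non-degenerate pairing on $E$, because $\eta$ is a non-degenerate element of $\Lambda^2E$. By \eqref{eq:sigma}, $\sigma$ is non-degenerate.

Proposition~\ref{prop:action}(i) now gives a horizontal action $\Phi$. Let $N$ be a fiber of $\pi$. The homotopy sequence of the fibration shows that $N$ is aspherical and that $\pi_1(N)$ is a direct summand of $\pi_1(M)$ of rank $2n-b$. So $N$ is homotopy equivalent to a torus, and restriction identifies $H^1(N)$ with $H^1(M)/E\cong E'$. The map $\gamma_0=\Phi_{-\alpha}\circ f$ preserves $N$ and is homotopic to $f$ in $M$. The Lefschetz number of $\gamma_0|_N$ is therefore
\[
\det\bigl(\id-f^*|_{E'}\bigr)\neq0.
\]
Thus $\gamma_0$ has a fixed point, and $\gamma_0=\id$ by Lemma~\ref{lem:central}(i).

It follows that $f=\Phi_\alpha$ is homotopic to the identity. Hence $E=H^1(M)$ and $b=2n$. The fibers of $\pi$ are then connected and zero-dimensional, so $\pi$ is a diffeomorphism. It conjugates $f$ to the Diophantine translation by $\alpha$. \qed

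\subsection{Proof of Theorem \ref{thm:C} (ii): dimension at most four}

A minimal diffeomorphism of a manifold of positive dimension has no periodic points, so \ref{F1} applies to $f$. If $\dim M=2$, then $M$ is a torus and part (i) applies.

Let $\dim M=4$. The classes $1$, $[\omega]$ and $[\omega]^2$ are invariant, so the eigenvalue $1$ has multiplicity at least three on $H^{\rm even}(M)$. By Poincar\'e duality its multiplicity on $H^{\rm odd}(M)$ is $2b$. Hence $b\geq2$ by \ref{F1}, and $b\leq4$ by Lemma~\ref{lem:fibration}.

If $b=4$, then $\pi$ is the required conjugacy. If $b=3$, then $\dim\ker\sigma$ is odd and at most one, so it equals one. If $b=2$ and $\sigma=0$, then $\dim\ker\sigma=2$. In these last two cases, Proposition~\ref{prop:action}(ii) and Theorem~\ref{thm:A} show that $f$ is conjugate to a Diophantine translation.

It remains to exclude the case where $b=2$ and $\sigma$ is non-degenerate. By Proposition~\ref{prop:action}(i) there is then a horizontal action. A fiber $N$ is a closed symplectic surface, and the holonomy maps $\gamma_0,\gamma_1,\gamma_2$ preserve its orientation. If $\chi(N)\neq0$, then each holonomy map has a periodic point by \ref{F1}, which contradicts Lemma~\ref{lem:holonomy}. So $N$ is a $2$-torus.

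By Lemma~\ref{lem:central}(i), each $\gamma_j$ is the identity or has no fixed point. In either case the Lefschetz number of $\gamma_j|_N$ is zero. So $\gamma_j$ acts on $H^1(N)$ with determinant one and trace two, and this action is unipotent. Commuting unipotent matrices have a common fixed vector. Let $\beta\in H^1(N)$ be a non-zero class fixed by all three maps.

The monodromy of $\pi$ is generated by $\gamma_1$ and $\gamma_2$. The Serre spectral sequence gives the exact sequence
\[
0\to H^1(\T^2)\to H^1(M)\to H^1(N)^{\gamma_1,\gamma_2}\to H^2(\T^2)\to H^2(M).
\]
The last arrow is injective, because $ds_1\wedge ds_2\wedge\omega$ is a volume form by \eqref{eq:sigma}. Hence $\beta$ is the restriction of a class $\tilde\beta\in H^1(M)$. The class
\[
f^*\tilde\beta-\tilde\beta=\gamma_0^*\tilde\beta-\tilde\beta
\]
restricts to zero on $N$, so it lies in $\pi^*H^1(\T^2)=E$. Since $E$ is the whole generalized eigenspace for the eigenvalue $1$, we conclude that $\tilde\beta\in E$. Then $\beta=0$, a contradiction. \qed

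\subsection{Proofs of Corollaries \ref{cor:D} and \ref{cor:E}}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Let $v\in[\g,\g]$ be a non-zero vector fixed by $H$, and let $F=\Ad(G)v$. As $v$ is not central, $F$ has positive dimension. An invariant inner product identifies $F$ with a coadjoint orbit. So $F$ is symplectic, $\chi(F)>0$, and $G$ acts on $F$ by Hamiltonian diffeomorphisms.

The submersion $(x,gH)\mapsto(x,\Ad(g)v)$ semiconjugates the given map to the skew product
\[
(x,y)\mapsto(x+\alpha,\Ad(A(x))y)
\]
on $\T^d\times F$. This skew product is not cohomology free, by Theorem~\ref{thm:B}. By Lemma~\ref{lem:basic}(ii), neither is the given map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:E}]
In both cases the manifold is orientable. A globally hypoelliptic vector field on a closed connected orientable manifold is cohomology free \cite{ChenChi,Forni}. So assume that the field is cohomology free.

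A non-constant first integral cannot be cohomologous to a constant, so $\nu\neq0$. After permuting the coordinates we may assume $\nu_d\neq0$. Then $\{x_d=0\}$ is a connected global cross section with constant return time $1/|\nu_d|$. By Lemma~\ref{lem:return}, its return map is cohomology free.

In case (i) the return map is an automorphism of a principal $G$-bundle over $\T^{d-1}$, and it covers a translation. By Theorem~\ref{thm:A} it is conjugate to a Diophantine translation. The suspension of such a translation with constant roof is a Diophantine linear flow.

In case (ii) the return map has the form \eqref{eq:skew} over $\T^{d-1}$, with $h=\id$. This contradicts Theorem~\ref{thm:B}.
\end{proof}

\end{document}
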